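\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{{\tt T}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{Theorem \ref{#1} (restated).}\itshape}{\par\medskip}

\title{The optimal number of Minkowski symmetrizations\\ for rounding a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, to first order in $n$, how many Minkowski symmetrizations are needed to make an arbitrary convex body in $\R^n$ almost a Euclidean ball. Klartag proved in 2002 that $5n$ suffice, while the known lower bound was $n-1$. We show that the optimal constant is $2$. Symmetrizing along two random orthonormal bases gives relative error $O(\log n/\sqrt n)$. Conversely, we construct a body for which every choice of directions needs at least $(2-C/\log(1/\varepsilon))n$ steps to reach error $\varepsilon$, for $1/n\le\varepsilon\le1/2$. If only a bounded distance from the ball is required, the optimal constant is $1$: we prove that $n+O(\sqrt n)$ steps suffice. The symmetrization process resembles Shao's reflection Kaczmarz algorithm, in which projections are replaced by reflections and the resulting points on a sphere are averaged.
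\end{abstract}

\section{Introduction}

Symmetrization is a basic tool for proving geometric inequalities. One applies a simple operation that moves the quantity of interest in a known direction, and repeats it until the body is close to a ball. It is natural to ask how many repetitions are needed.

Let $K\subset\R^n$ be a nonempty compact convex set with support function $h_K(\theta)=\max_{x\in K}\ip{x}{\theta}$. For a unit vector $u$, let $R_u=I-2uu^\TT$ be the reflection in $u^\perp$. The \emph{Minkowski symmetrization} of $K$ along $u$ is
\begin{equation}\label{eq:def}
M_uK=\tfrac12(K+R_uK).
\end{equation}
It preserves $w(K)=\int h_K\,d\sigma$, which is half of the mean width. Here $\sigma$ is the uniform probability measure on $S^{n-1}$. The target of the process is therefore $w(K)B$, where $B$ is the Euclidean unit ball.

In 1988, Bourgain, Lindenstrauss and Milman \cite{BLM} showed that $Cn\log n+C(\varepsilon)n$ independent random directions give relative error $\varepsilon$ when $n$ is large. For such directions the term $n\log n$ cannot be removed \cite{K00}. In 2002, Klartag \cite{K02} used orthonormal bases to prove that $5n$ symmetrizations give error $O(\log\log n/\sqrt{\log n})$. In the other direction, a segment needs $n-1$ symmetrizations to acquire an interior \cite{K04}. To our knowledge, the optimal constant has remained between $1$ and $5$ since then.

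The process has an analogue in linear systems. If $K$ is a single point $x$, then (\ref{eq:def}) sends it to $(I-uu^\TT)x$, which is a step of the Kaczmarz method. Shao \cite{Shao} studied the Kaczmarz method with every projection replaced by a reflection. The iterates then stay on a sphere, a pass through the rows is an orthogonal matrix, and the solution is recovered by averaging the iterates and restarting. In the same way, a sequence of Minkowski symmetrizations averages $h_K$ over points generated by reflections on a sphere. For the upper bounds, we estimate the error of this average after one pass and then restart. For the lower bound, we replace the Kaczmarz projections by reflections in a larger space. The constant $2$ comes from the orthogonality of their product.

\subsection{Our results}

The letters $c,C,n_0$, with or without subscripts, denote positive absolute constants.

\begin{defn}
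Let $N(n,\varepsilon)$ be the least $N$ such that every convex body $K\subset\R^n$ can be transformed, by at most $N$ Minkowski symmetrizations, into a body $K'$ with
\[
(1-\varepsilon)w(K)B\subset K'\subset(1+\varepsilon)w(K)B .
\]
The directions may depend on $K$.
\end{defn}

A \emph{sweep} is a sequence of $n$ symmetrizations along an orthonormal basis. It is \emph{random} if the basis consists of the columns of a Haar distributed matrix in $SO(n)$.

\subsubsection{Almost Euclidean bodies}

\begin{restated}{thm:two}
Let $n\geq2$, and let $K'$ be obtained from a nonempty compact convex set $K\subset\R^n$ by two independent random sweeps. Then
\[
\E\max_{\theta\in S^{n-1}}|h_{K'}(\theta)-w(K)|\le C\frac{\log n}{\sqrt n}\,w(K).
\]
\end{restated}

These directions use no information about $K$. Nevertheless, no choice of directions does essentially better in the worst case.

\begin{restated}{thm:lower}
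For each $n\ge n_0$ there is a convex body $K=-K\subset\R^n$ with the following property. If $1/n\le\varepsilon\le1/2$, and $N$ Minkowski symmetrizations transform $K$ into a subset of $(1+\varepsilon)w(K)B$, then
\[
N\ge\Big(2-\frac{C}{\log(1/\varepsilon)}\Big)n .
\]
\end{restated}

Together, the two theorems give
\[
N(n,\varepsilon_n)=(2-o(1))\,n\qquad\text{whenever }\varepsilon_n\to0\text{ and }\varepsilon_n\ge C\log n/\sqrt n .
\]
For fixed $\varepsilon$, some loss in the constant $2$ is unavoidable in Theorem \ref{thm:lower}. Proposition \ref{prop:fixed} shows that $N(n,\varepsilon)\le(2-c\varepsilon^2)n+O(\sqrt n)$ for large $n$.

\subsubsection{Bodies at a bounded distance from the ball}

If a constant factor is allowed, the second sweep can be saved, and the bound given by a segment is asymptotically sharp.

\begin{restated}{thm:iso}
Let $n\ge n_0$. Every convex body $K\subset\R^n$ can be transformed, by $n+2\lceil\sqrt n\rceil$ Minkowski symmetrizations, into a body $K''$ with $c\,w(K)B\subset K''\subset C\,w(K)B$.
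\end{restated}

\subsection{Comparison with previous bounds}

Table \ref{tab} lists the upper bounds. Its last column gives the range of the final support function divided by $w(K)$.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
Reference & \# symmetrizations & Range\\ \hline
Bourgain--Lindenstrauss--Milman \cite{BLM} & $Cn\log n+C(\varepsilon)n$ & $1\pm\varepsilon$\\
Klartag \cite{K02} & $5n$ & $1\pm C\log\log n/\sqrt{\log n}$\\
Klartag \cite{K04} & $Cn\log(1/\varepsilon)$ & $1\pm\varepsilon$\\
Theorem \ref{thm:two} & $2n$ & $1\pm C\log n/\sqrt n$\\
Theorem \ref{thm:iso} & $n+2\lceil\sqrt n\rceil$ & $[c,C]$\\ \hline
\end{tabular}
\caption{Upper bounds for Minkowski symmetrization. The leading constants in the last two rows are optimal.}
\label{tab}
\end{table}

\begin{enumerate}
\item Theorem \ref{thm:two} improves both the number of steps and the error in \cite{K02}. For an error of this size, \cite{K04} gives $O(n\log n)$ steps. For errors smaller than $\log n/\sqrt n$, we do not improve the upper bound of \cite{K04}.
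\item We know of no earlier lower bound of the form $(1+c)n$ for a fixed $\varepsilon$. By Theorem \ref{thm:iso}, such a bound is false if a large constant distance is allowed.
\end{enumerate}

\subsection{Related work}

The closest work is \cite{K02}. The use of successive sweeps is due to Klartag, and so is the fact that one random sweep reduces the radius to $O(\sqrt{\log n})\,w(K)$. What we add on this side is a sharp two-sided estimate for one sweep of an arbitrary Lipschitz function (Theorem \ref{thm:sweep}). Its proof combines the transportation method of Marton \cite{Marton} and Talagrand \cite{Talagrand} with the idea of bounding the bias of a maximizer by the information it carries \cite{RZ}. That idea was applied scale by scale in \cite{AAV}.

Averages of reflected points go back to Cimmino \cite{Cimmino}. Steinerberger \cite{Stein} analyzed random reflections with restarts, and Shao \cite{Shao} treated a fixed order using the Brady--Watt formula \cite{BW}. The product of reflections in Lemma \ref{lem:lift} is an instance of that formula. It is also a form of the classical unitary dilation of a contraction.

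Almost sure rates in a fixed dimension were obtained by Coupier and Davydov \cite{CD}. For the related Steiner symmetrization, see \cite{KM,K04} for quantitative results and \cite{Ulivelli} for recent work on convergence.

\subsection{Outline of this paper}

Section \ref{sec:pre} collects the tools. Section \ref{sec:upper} proves the estimate for one sweep and deduces the upper bounds. Section \ref{sec:lower} proves the lower bound.

\section{Preliminaries}\label{sec:pre}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, and $P_E$ for the orthogonal projection onto a subspace $E$. Logarithms are natural. Put $\rad(K)=\max_{x\in K}|x|$. The function $h_K$ is Lipschitz with constant $\rad(K)$.

For a compact set $Z$, let $\ell(Z)=\E\max_{x\in Z}\ip xg$, where $g$ is a standard Gaussian vector. This number does not depend on the ambient dimension, and $\ell(P_EZ)\le\ell(Z)$ by Jensen's inequality. In $\R^n$,
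\begin{equation}\label{eq:lw}
\ell(K)=\kappa_nw(K),\qquad \sqrt{n/2}\le\kappa_n:=\E|g|\le\sqrt n .
\end{equation}
Minkowski symmetrization preserves $\ell$, inclusions, Minkowski sums and symmetry about the origin. It fixes centered balls.

Given unit vectors $u_1,\dots,u_N$, let $P_k=I-u_ku_k^\TT$. Let $\xi_1,\xi_2,\dots$ be independent uniform signs, and set
\begin{equation}\label{eq:U}
U_\xi=(P_N+\xi_Nu_Nu_N^\TT)\cdots(P_1+\xi_1u_1u_1^\TT).
\end{equation}
Each factor is the identity or a reflection, so the points $U_\xi\theta$ lie on a sphere. Their mean is the Kaczmarz iterate $P_N\cdots P_1\theta$. Since $h_{M_uK}=(h_K+h_K\circ R_u)/2$, induction gives
\begin{equation}\label{eq:orbit}
h_{K'}(\theta)=\E_\xi\,h_K(U_\xi\theta)\qquad\text{for } K'=M_{u_1}\cdots M_{u_N}K .
\end{equation}
For a sweep along $o_1,\dots,o_n$, this reads $h_{K'}(\sum\theta_io_i)=\E_\xi h_K(\sum\xi_i\theta_io_i)$. In particular, the result of a sweep is invariant under each $R_{o_i}$, and it does not change when $K$ is translated.

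The first lemma describes the expansion of $U_\xi$ in the signs.

\begin{lem}\label{lem:lift}
Define
\[
T=P_N\cdots P_1,\qquad x_k=P_1\cdots P_{k-1}u_k,\qquad y_k=P_N\cdots P_{k+1}u_k .
\]
Let $\gamma_{lk}=\ip{u_l}{P_{l-1}\cdots P_{k+1}u_k}$ for $l>k$, and $\gamma_{lk}=0$ otherwise. Then
\begin{equation}\label{eq:walsh}
U_\xi=T+\sum_{p\ge1}\ \sum_{k_1<\dots<k_p}\xi_{k_1}\cdots\xi_{k_p}\,\gamma_{k_pk_{p-1}}\cdots\gamma_{k_2k_1}\,y_{k_p}x_{k_1}^\TT .
\end{equation}
The matrices $X=(x_1,\dots,x_N)$, $Y=(y_1,\dots,y_N)$ and $\Gamma=(\gamma_{lk})$ have operator norm at most $1$, and
\begin{equation}\label{eq:count}
2\|T\|_F^2+\sum_{k=1}^N|x_k|^2|y_k|^2\ge2n-N .
\end{equation}
\end{lem}

\begin{proof}
Expanding (\ref{eq:U}) gives (\ref{eq:walsh}). Now replace $P_k$ by the reflection $\mathcal R_k$ of $\R^n\times\R^N$ in the hyperplane orthogonal to $(u_k,-e_k)$. Applied to $(x,z)$, it replaces $x$ by $P_kx+z_ku_k$ and $z_k$ by $\ip x{u_k}$. Following the vectors $(x,0)$ and $(0,e_k)$ through the reflections, we find
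\[
\mathcal R_N\cdots\mathcal R_1=\begin{pmatrix}T&Y\\X^\TT&\Gamma\end{pmatrix}.
\]
This matrix is orthogonal, so each block has norm at most $1$. Its first $n$ columns and its first $n$ rows are unit vectors, so
\[
\sum_k|x_k|^2=\sum_k|y_k|^2=n-\|T\|_F^2 .
\]
Summing the inequalities $(1-|x_k|^2)(1-|y_k|^2)\ge0$ gives (\ref{eq:count}).
\end{proof}

We write $\KL(\mu\|\nu)$ for relative entropy. With the metric induced by the Frobenius inner product, $SO(d)$ has Ricci curvature $(d-2)/4$. The following facts are consequences of the Bakry--\'Emery criterion and the Otto--Villani theorem; see \cite{Meckes,OV}.

\begin{lem}\label{lem:SO}
Let $d\ge3$, and let $\nu$ be the Haar measure on $SO(d)$.
\begin{enumerate}
\item[(a)] If $f$ is $1$-Lipschitz for $\|\cdot\|_F$, then $\E_\nu e^{\lambda(f-\E_\nu f)}\le e^{2\lambda^2/(d-2)}$ for all real $\lambda$.
\item[(b)] For any probability measure $\mu$ on $SO(d)$, there is a coupling of $g\sim\mu$ and $g'\sim\nu$ with $\E\|g-g'\|_F^2\le8\KL(\mu\|\nu)/(d-2)$.
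\end{enumerate}
\end{lem}

An \emph{$m$-frame} is an ordered list of $m$ orthonormal vectors. We will use (b) in the following form.

\begin{lem}\label{lem:frame}
Let $E$ be a Euclidean space of dimension $d\ge3$, and let $m<d$. Let $\mu$ be a probability measure on the $m$-frames of $E$, and let $\nu$ be the uniform one. There is a random pair $(V,Q)$ with $Q\in SO(E)$, $V\sim\mu$, $QV\sim\nu$ and
\[
\E\|Q-I\|_F^2\le8\KL(\mu\|\nu)/(d-2).
\]
\end{lem}

\begin{proof}
Fix a frame $V_0$. As $m<d$, the map $g\mapsto gV_0$ sends the Haar measure of $SO(E)$ to $\nu$. Lift $\mu$ to $SO(E)$ uniformly along the fibers of this map. The lift has relative entropy $\KL(\mu\|\nu)$. Take $(g,g')$ from Lemma \ref{lem:SO}(b), and put $V=gV_0$ and $Q=g'g^{-1}$.
\end{proof}

Finally, we recall four standard estimates. The first three are in \cite[Chapters 7 and 8]{Ver}, and the last is in \cite{Ball}.

\begin{lem}\label{lem:std}
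\begin{enumerate}
\item[(a)] (Sudakov) If $Z$ consists of $m$ points at mutual distances at least $t$, then $\ell(Z)\ge ct\sqrt{\log m}$.
\item[(b)] If $K=-K$ and $E$ is a uniformly random $k$-dimensional subspace of $\R^n$, then $\E\rad(P_EK)\le C(w(K)+\sqrt{k/n}\,\rad(K))$.
\item[(c)] (Vapnik--Chervonenkis) If $\sigma_m$ is the empirical measure of $m$ independent samples from $\sigma$, then $\E\sup_H|\sigma_m(H)-\sigma(H)|\le C\sqrt{n/m}$, where $H$ runs over all half-spaces.
\item[(d)] For a unit vector $a$ and $t\ge0$, we have $\sigma\{\theta:\ip a\theta\ge t\}\le e^{-nt^2/2}$.
\end{enumerate}
\end{lem}

\section{Upper bounds}\label{sec:upper}

The procedure behind Theorem \ref{thm:two} is Algorithm \ref{alg}. We first analyze a single sweep. We then apply the estimate twice, and finally show how much of the first sweep can be omitted when a larger error is allowed.

\begin{algorithm}[H]
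\caption{Rounding by two sweeps}\label{alg}
\begin{algorithmic}[1]
\Require A nonempty compact convex set $K\subset\R^n$.
\Ensure A set $K'$ at expected Hausdorff distance $O(w(K)\log n/\sqrt n)$ from $w(K)B$.
\State Apply a random sweep to $K$, and call the result $K_1$.
\State Restart from $K_1$ with an independent random sweep, and output the result $K'$.
\end{algorithmic}
\end{algorithm}

\subsection{One sweep}

\begin{thm}\label{thm:sweep}
Let $n\ge2$, and let $h:S^{n-1}\to\R$ be $1$-Lipschitz. Let $O\in SO(n)$ be Haar distributed, with columns $o_1,\dots,o_n$. Then
\[
\E\max_{\theta\in S^{n-1}}\Big|\E_\xi h\Big(\sum_{i=1}^n\xi_i\theta_io_i\Big)-\int h\,d\sigma\Big|\le C_0\sqrt{\frac{\log n}{n}} .
\]
\end{thm}

The difficulty is that the worst $\theta$ depends on $O$. However, its $m$ largest coordinates can be described with $O(m\log n)$ bits, so the columns they select are close to a uniform frame. We correct these columns by small rotations, one dyadic block at a time. Because of the random signs, the errors of different blocks add in squares.

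\begin{proof}
We may assume that $n\ge16$ and $\int h\,d\sigma=0$. Write $f_O(\theta)=\E_\xi h(\sum\xi_i\theta_io_i)$. This function is $1$-Lipschitz in $\theta$ and in $O$, and it depends on $\theta$ only through the $|\theta_i|$.

\medskip
\emph{Step 1: discretization.}
Let $\Theta$ be the finite set of unit vectors with $\theta_i\ge0$ and $n^2\theta_i^2\in\mathbb Z$ for all $i$. Given a nonnegative unit vector $\theta$, round each $n^2\theta_i^2$ up or down while keeping the sum equal to $n^2$. This gives $\theta'\in\Theta$ with
\[
|\theta-\theta'|^2\le\sum_i|\theta_i^2-(\theta_i')^2|\le1/n .
\]
So it suffices to maximize over $\Theta$.

Choose $J$ with $2^J\le n<2^{J+1}$. Partition $\{1,\dots,n\}$ into the blocks
\[
I_j=\{2^{j-1},\dots,2^j-1\}\quad(1\le j<J),\qquad I_J=\{2^{J-1},\dots,n\}.
\]
For $\theta\in\Theta$, let $t_i=\theta_{\pi(i)}$ be its nonincreasing rearrangement. Here and below, ties are broken by a fixed rule. Let $d_j$ be the smallest element of $\{1,2^{-1},\dots,2^{-J}\}$ that is at least $t_{2^{j-1}}$. We call $d=(d_1,\dots,d_J)$ the \emph{profile} of $\theta$. Profiles are nonincreasing, so there are at most $\binom{2J}{J}\le n^2$ of them. Monotonicity of the $t_i$ gives $\sum_j2^jt_{2^{j-1}}^2\le4$. Since $d_j\le\max(2t_{2^{j-1}},2^{-J})$, we have
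\begin{equation}\label{eq:profile}
t_i\le d_j\quad(i\in I_j),\qquad\sum_{j=1}^J2^jd_j^2\le17 .
\end{equation}

Let $Z_d(O)$ be the maximum of $f_O(\theta)$ over the $\theta\in\Theta$ with profile $d$. We will prove that
\begin{equation}\label{eq:goal}
\E Z_d\le C\sqrt{\log n/n}.
\end{equation}
The same bound then holds for $-h$. This gives at most $2n^2$ functions of $O$, each $1$-Lipschitz. By Lemma \ref{lem:SO}(a), the expectation of their maximum exceeds their largest expectation by at most $C\sqrt{\log n/n}$. Thus (\ref{eq:goal}) implies the theorem.

\medskip
\emph{Step 2: the entropy of each block.}
Fix $d$, and let $\theta=\theta(O)$ attain $Z_d(O)$. Now $\pi$ and $t$ are random. Put $v_i=o_{\pi(i)}$, and define the labels and frames
\[
L_j=(\pi(i),t_i)_{i\in I_j},\qquad V_j=(v_i)_{i\in I_j,\ i<n}.
\]
Let $E_j$ be the orthogonal complement of the vectors in $V_1,\dots,V_{j-1}$. Then $\dim E_j>n/2$, and $V_j$ is a frame of $E_j$ with fewer than $\dim E_j$ vectors. Let $\nu_j$ be the uniform measure on such frames. Let $\mu_j$ be the conditional law of $V_j$ given
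\[
\mathcal G_j=(L_1,\dots,L_j,V_1,\dots,V_{j-1}).
\]

Let $\mathcal L_j$ be the set of possible values of $(L_1,\dots,L_j)$. The first $j$ blocks contain at most $2^{j+1}$ indices, and each pair $(\pi(i),t_i)$ has at most $n(n^2+1)\le n^4$ values. Hence $\log|\mathcal L_j|\le2^{j+3}\log n$.

Any fixed list of at most $n-1$ distinct columns of $O$ is a uniform frame. So for each $\lambda\in\mathcal L_j$ and each measurable set $A$ of frames,
\[
\Pr\big[(L_1,\dots,L_j)=\lambda,\ (V_1,\dots,V_j)\in A\big]
\]
is at most the uniform measure of $A$. Consequently the joint law of $(\mathcal G_j,V_j)$ has density at most $|\mathcal L_j|$ with respect to the product of the uniform measures on $\mathcal L_j$ and on frames. Its relative entropy is therefore at most $\log|\mathcal L_j|$. Under the product measure, the conditional law of $V_j$ is $\nu_j$. The chain rule now gives
\begin{equation}\label{eq:KL}
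\E\KL(\mu_j\|\nu_j)\le2^{j+3}\log n .
\end{equation}

\medskip
\emph{Step 3: correcting the frames.}
Apply Lemma \ref{lem:frame} to $\mu_j$. The coupling can be chosen to depend measurably on $\mathcal G_j$ \cite[Corollary 5.22]{Villani}. It defines a law for a rotation $Q_j\in SO(E_j)$ given $(\mathcal G_j,V_j)$. Given $O$, draw $Q_1,\dots,Q_J$ independently from these laws, and extend $Q_j$ by the identity on $E_j^\perp$.

Put $\mathcal F_j=(\mathcal G_j,Q_1,\dots,Q_{j-1})$. The laws used to draw $Q_1,\dots,Q_{j-1}$ depend only on $\mathcal G_j$. So these rotations are conditionally independent of $(O,Q_j)$ given $\mathcal G_j$. It follows that $Q_jV_j$ has law $\nu_j$ given $\mathcal F_j$.

By (\ref{eq:KL}), $\E\|Q_j-I\|_F^2\le C2^j\log n/n$. Let $W_j=Q_1\cdots Q_j$ and $W_0=I$. Since $\|W_j-I\|_F\le\sum_{l\le j}\|Q_l-I\|_F$, the triangle inequality in $L^2$ gives
\begin{equation}\label{eq:W}
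\E\|W_j-I\|_F^2\le C2^j\log n/n .
\end{equation}

Define $v_i'=W_Jv_i$ and $E_j'=W_{j-1}E_j$. If $i\in I_j$, the rotations $Q_l$ with $l>j$ fix $v_i$, so $v_i'=W_jv_i$. Thus, given $\mathcal F_j$, the frame $V_j'=W_{j-1}Q_jV_j$ is uniform in $E_j'$. Its orthogonal complement in $E'_j$ is $E_{j+1}'$ when $j<J$.

\medskip
\emph{Step 4: the corrected point is uniform.}
Take the signs $\xi_i$ independent of everything else, and put
\[
Y_j=\sum_{i\ge2^{j-1}}\xi_it_iv_i',\qquad\rho_j^2=1-\sum_{i<2^{j-1}}t_i^2 .
\]
We claim that, given $\mathcal F_j$, the vector $Y_j$ is uniform on the sphere of radius $\rho_j$ in $E_j'$.

For $j=J$, the coefficients $t_i$ are determined by $\mathcal F_J$. The frame $V_J'$ is uniform, and $\xi_nv_n'$ is a uniform choice between its two unit normals in $E_J'$. This proves the claim for $j=J$.

Suppose that it holds for $j+1$. The numbers $\rho_{j+1}$ and $t_i$, $i\in I_j$, are determined by $\mathcal F_j$. So, given $\mathcal F_j$, the vector $Y_j$ can be generated as follows. Choose a uniform frame $V_j'$ in $E_j'$, form $\sum_{i\in I_j}\xi_it_iv_i'$, and add a uniform vector of length $\rho_{j+1}$ in the complement of the frame. The resulting law is invariant under the orthogonal group of $E_j'$, which proves the claim.

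In particular, $Y_1$ has law $\sigma$, so $\E h(Y_1)=0$. Let $X=\sum_i\xi_it_iv_i$, so that $\E h(X)=\E Z_d$. Averaging over the signs and using (\ref{eq:profile}) and (\ref{eq:W}), we obtain
\[
\E|X-Y_1|^2=\E\sum_it_i^2|v_i-v_i'|^2\le\sum_jd_j^2\,\E\|I-W_j\|_F^2\le\frac{C\log n}{n}.
\]
As $h$ is $1$-Lipschitz, (\ref{eq:goal}) follows.
\end{proof}

\begin{rem}
The order $\sqrt{\log n/n}$ is sharp. Take $h(x)=|x_1|$, and let $\theta$ be the coordinate vector that selects the entry of largest absolute value in the first row of $O$.
\end{rem}

Write $M_OK$ for the result of the sweep along the columns of $O$. By (\ref{eq:orbit}) and Theorem \ref{thm:sweep},
\begin{equation}\label{eq:sweepK}
\E\max_{\theta\in S^{n-1}}|h_{M_OK}(\theta)-w(K)|\le C_0\rad(K)\sqrt{\log n/n}.
\end{equation}

\subsection{Case 1: the error tends to zero}

\begin{thm}\label{thm:two}
Let $n\geq2$, and let $K'$ be obtained from a nonempty compact convex set $K\subset\R^n$ by two independent random sweeps. Then
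\[
\E\max_{\theta\in S^{n-1}}|h_{K'}(\theta)-w(K)|\le C\frac{\log n}{\sqrt n}\,w(K).
\]
\end{thm}

\begin{proof}
A translation changes neither $w(K)$ nor $K'$, so assume that $0\in K$. Then $h_K(\theta)\ge\max(\ip x\theta,0)$ for every $x\in K$. Integrating gives $\rad(K)\le\sqrt{2\pi n}\,w(K)$. By (\ref{eq:sweepK}), the result $K_1$ of the first sweep satisfies
\begin{equation}\label{eq:first}
\E\rad(K_1)\le C\sqrt{\log n}\;w(K).
\end{equation}
Now condition on $K_1$, apply (\ref{eq:sweepK}) to it, and use $w(K_1)=w(K)$.
\end{proof}

\subsection{Case 2: the error is a constant}

By (\ref{eq:sweepK}), one sweep gives an error $O(w(K))$ as soon as $\rad(K)=O(\ell(K)/\sqrt{\log n})$. The next lemma achieves this by working in a small subspace. It also provides a subset that will control the inradius. Put $m=\lceil\sqrt n\rceil$ and $\eta=1/(6C_0)$.

\begin{lem}\label{lem:prep}
Let $n\ge n_0$, and let $K=-K$ be a convex body with $\ell(K)=1$. There are $2m$ symmetrizations that transform $K$ into a body $K'$ such that
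\begin{enumerate}
\item[(a)] $\rad(K')\le C/\sqrt{\log n}$;
\item[(b)] $K'$ contains a compact convex set $L$ with $\ell(L)\ge c$ and $\rad(L)\le\eta\,\ell(L)/\sqrt{\log n}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $z_1,\dots,z_m\in K$ successively, each as far as possible from the preceding ones. Let $Z$ be this set, and let $t=\max_{x\in K}\operatorname{dist}(x,Z)$. The points of $Z$ are at mutual distances at least $t$. By Lemma \ref{lem:std}(a),
\begin{equation}\label{eq:sud}
c_1t\sqrt{\log n}\le\ell(Z)\le1 .
\end{equation}
Let $F\supset Z$ be a subspace of dimension $m$. Then $Z\subset P_FK$ and $K\subset P_FK+tB$.

Apply Theorem \ref{thm:two} inside $F$ to $P_FK$. For large $n$, we get two sweeps of $F$ whose composition $M$ satisfies
\begin{equation}\label{eq:F}
\rad(MP_FK)\le2\ell(P_FK)/\kappa_m\le3\ell(P_FK)/\sqrt m .
\end{equation}
Use the same directions in $\R^n$, and set $K'=MK$. Then $K'\subset MP_FK+tB$. So (a) follows from (\ref{eq:sud}) and (\ref{eq:F}).

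For (b), let $c_2=\min(1/2,c_1\eta/2)$. Suppose first that $\ell(Z)\ge c_2$. Take $L=MP_FK$. It equals $P_FK'$, because $P_F$ commutes with the reflections used. The body $K'$ is invariant under $-I$. It is also invariant under $I-2P_F$, the product of the reflections of the last sweep. Hence it is invariant under $2P_F-I$, and convexity gives $L\subset K'$. We have $\ell(L)=\ell(P_FK)\ge c_2$, and (\ref{eq:F}) gives the bound on $\rad(L)$ for large $n$.

Suppose next that $\ell(Z)<c_2$. Then $t\le\eta/(2\sqrt{\log n})$ by (\ref{eq:sud}). Let $K_0=K\cap(t/2)B$. Since $K$ is symmetric and convex, $K\subset Z+2K_0$. Therefore $1\le1/2+2\ell(K_0)$. Take $L=MK_0$. Then $L\subset K'$, $\ell(L)\ge1/4$, and $\rad(L)\le t/2\le\eta\,\ell(L)/\sqrt{\log n}$.
\end{proof}

\begin{thm}\label{thm:iso}
Let $n\ge n_0$. Every convex body $K\subset\R^n$ can be transformed, by $n+2\lceil\sqrt n\rceil$ Minkowski symmetrizations, into a body $K''$ with $c\,w(K)B\subset K''\subset C\,w(K)B$.
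\end{thm}

\begin{proof}
The operation $K\mapsto(K-K)/2$ preserves $w$, commutes with all Minkowski symmetrizations, and fixes the result of a sweep. Our sequence will end with a sweep, so we may assume that $K=-K$. By scaling, assume also that $\ell(K)=1$.

Take $K'$ and $L$ from Lemma \ref{lem:prep}. By Markov's inequality, there is one $O$ for which the errors of both $K'$ and $L$ are at most three times the bound in (\ref{eq:sweepK}). Let $K''=M_OK'$. By (\ref{eq:lw}), on the unit sphere we have
\[
h_{K''}\le w(K)+C/\sqrt n\le(1+C)w(K)
\]
and
\[
h_{K''}\ge h_{M_OL}\ge w(L)-3C_0\eta\,\ell(L)/\sqrt n\ge w(L)/2\ge c\,w(K)/2 .\qedhere
\]
\end{proof}

An incomplete first sweep interpolates between Theorems \ref{thm:two} and \ref{thm:iso}.

\begin{prop}\label{prop:fixed}
If $n\ge n_0$ and $C_1\log n/\sqrt n\le\varepsilon\le1/2$, then $N(n,\varepsilon)\le(2-c_3\varepsilon^2)n+2\lceil\sqrt n\rceil$.
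\end{prop}

\begin{proof}
As above, assume that $K=-K$ and $\ell(K)=1$, and take $K'$ from Lemma \ref{lem:prep}. Let $k=\lceil c_3\varepsilon^2n\rceil\le n/2$. Choose a $k$-dimensional subspace $E$ for which $\rad(P_EK')$ obeys the bound of Lemma \ref{lem:std}(b). By (\ref{eq:first}), some sweep of $E^\perp$ reduces the radius of $P_{E^\perp}K'$ to at most $C\sqrt{\log n/n}$. These $n-k$ symmetrizations fix $P_EK'$. Since $K'\subset P_EK'+P_{E^\perp}K'$, they transform $K'$ into a body of radius at most
\[
C\Big(\sqrt{\frac{k}{n\log n}}+\sqrt{\frac{\log n}{n}}\Big).
\]
By (\ref{eq:sweepK}), a final sweep gives error at most $C(\sqrt{k/n}+\log n/\sqrt n)\,w(K)$. This is at most $\varepsilon w(K)$ if $c_3$ is small and $C_1$ is large.
\end{proof}

\section{The lower bound}\label{sec:lower}

Suppose that $N$ is well below $2n$. By (\ref{eq:count}), either the constant term of $U_\xi$ is large, or many of its terms of degree one are large. We construct a single body that detects both situations, for every choice of directions. It is a ball with polynomially many long spikes. Put
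\[
\beta=\tfrac12\sqrt{\log n/n},\qquad r=8\beta .
\]

\begin{lem}\label{lem:body}
For $n\ge n_0$ there are unit vectors $a_1,\dots,a_{n^2}$ such that, for every $y\in\R^n$, a fraction at least $n^{-1/4}$ of them satisfy $\ip{a_j}y\ge\beta|y|$. Moreover, the body
\begin{equation}\label{eq:body}
K=\operatorname{conv}\big(rB\cup\{\pm a_1,\dots,\pm a_{n^2}\}\cup\{\pm e_1,\dots,\pm e_n\}\big)
\end{equation}
satisfies $w(K)\le(1+1/n)r$.
\end{lem}

\begin{proof}
Let $|y|=1$ and $a\sim\sigma$. The density of $\ip ay$ is $b_n(1-t^2)^{(n-3)/2}$, where $b_n\sim\sqrt{n/(2\pi)}$. Integrating over $[\beta,\beta+n^{-1/2}]$ gives $\Pr[\ip ay\ge\beta]\ge n^{-1/8-o(1)}$. By Lemma \ref{lem:std}(c), there are $n^2$ unit vectors whose empirical measure is within $Cn^{-1/2}$ of $\sigma$ on every half-space. They satisfy the first claim for large $n$.

By Lemma \ref{lem:std}(d), the set where $h_K>r$ has measure at most $2(n^2+n)e^{-nr^2/2}\le4n^{-6}$. As $h_K\le1$, we get $w(K)\le r+4n^{-6}\le(1+1/n)r$.
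\end{proof}

\begin{thm}\label{thm:lower}
For each $n\ge n_0$ there is a convex body $K=-K\subset\R^n$ with the following property. If $1/n\le\varepsilon\le1/2$, and $N$ Minkowski symmetrizations transform $K$ into a subset of $(1+\varepsilon)w(K)B$, then
\[
N\ge\Big(2-\frac{C}{\log(1/\varepsilon)}\Big)n .
\]
\end{thm}

\begin{proof}
Let $K$ be the body (\ref{eq:body}), and let $K'=M_{u_1}\cdots M_{u_N}K$. We use the notation of Lemma \ref{lem:lift}. Put
\[
\delta=\frac{2^{17}}{\log(1/\varepsilon)},\qquad\tau=\sqrt{\delta/8},\qquad s=\lceil2^{15}/\delta\rceil ,
\]
and suppose that $N<(2-\delta)n$. Then $\delta<2$, so $\log(1/\varepsilon)>2^{16}$. It follows that
\[
s\le\tfrac12\log(1/\varepsilon)\le\log n,\qquad2^{-s}\ge\sqrt\varepsilon>3\varepsilon,\qquad\tau^2\ge1/\log n,\qquad\tau\sqrt s\ge64 .
\]
In particular, for $n\ge n_0$,
\begin{equation}\label{eq:large}
\tau\ge2r,\qquad s(3\sqrt n+1)\le\frac{\delta n^{3/4}}4,\qquad sn^{-1/4}\le\min\Big(\frac{\tau^2}4,\frac{\tau}{8\sqrt s}\Big).
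\end{equation}
By Lemma \ref{lem:body}, $(1+\varepsilon)w(K)\le(1+3\varepsilon)r$. So it suffices to find a unit vector $\theta$ with
\begin{equation}\label{eq:excess}
h_{K'}(\theta)\ge(1+2^{-s})r .
\end{equation}

\emph{Case 1: $\|T\|_F^2\ge\delta n/4$.}
Then $|T^\TT e_i|\ge\tau$ for some $i$. Let $\theta=T^\TT e_i/|T^\TT e_i|$. Since $e_i\in K$, (\ref{eq:orbit}) gives
\[
h_{K'}(\theta)\ge\E_\xi\ip{e_i}{U_\xi\theta}=\ip{e_i}{T\theta}\ge\tau\ge2r .
\]

\emph{Case 2: $\|T\|_F^2<\delta n/4$.}
By (\ref{eq:count}), $\sum_k|x_k|^2|y_k|^2\ge\delta n/2$. The indices with $|x_k||y_k|<\tau$ contribute at most $2n\tau^2=\delta n/4$, and every term is at most $1$. So at least $\delta n/4$ indices satisfy $|x_k||y_k|\ge\tau$. By Lemma \ref{lem:body} and double counting, there is one vector $a=a_j$ such that at least $\delta n^{3/4}/4$ of these indices also satisfy $\ip a{y_k}\ge\beta|y_k|$. Call these indices \emph{good}, and write $\alpha_k=\ip a{y_k}$. For good $k$,
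\begin{equation}\label{eq:good}
|x_k|\ge\tau,\qquad\alpha_k|x_k|\ge\beta\tau .
\end{equation}

We next select good indices that hardly interact. For each $k$, Lemma \ref{lem:lift} shows that each of the sums $\sum_l\ip{x_l}{x_k}^2$, $\sum_l\gamma_{lk}^2$ and $\sum_l\gamma_{kl}^2$ is at most $1$. Hence there are at most $3\sqrt n$ indices $l$ for which one of $|\ip{x_l}{x_k}|$, $|\gamma_{lk}|$, $|\gamma_{kl}|$ exceeds $n^{-1/4}$. By (\ref{eq:large}), a greedy choice gives a set $S$ of $s$ good indices with
\[
|\ip{x_k}{x_l}|\le n^{-1/4},\qquad|\gamma_{lk}|\le n^{-1/4}\qquad(k,l\in S,\ k\ne l).
\]

Let $z=\sum_{l\in S}x_l/|x_l|$. By (\ref{eq:large}) and (\ref{eq:good}),
\[
|z|^2\le s+\frac{s^2n^{-1/4}}{\tau^2}\le2s,\qquad\ip{x_k}z\ge|x_k|-\frac{sn^{-1/4}}\tau\ge\frac34|x_k|\quad(k\in S).
\]
Thus $\theta=z/|z|$ satisfies $\ip{x_k}\theta\ge|x_k|/(2\sqrt s)$ for all $k\in S$.

Now condition on the signs $\xi_k$, $k\in S$. In the conditional expectation of (\ref{eq:walsh}), only $T$ and the terms with all indices in $S$ remain. Group these terms by their largest index $k$. This gives
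\[
\E\big[\ip a{U_\xi\theta}\mid\xi_k,\ k\in S\big]=\ip a{T\theta}+\sum_{k\in S}\xi_k\alpha_k\big(\ip{x_k}\theta+\Delta_k\big),
\]
where $\Delta_k$ collects the terms with $p\ge2$. For every value of the signs,
\[
|\Delta_k|\le\sum_{q\ge1}\binom{s}{q}n^{-q/4}\le2sn^{-1/4}\le\frac{|x_k|}{4\sqrt s}.
\]
Therefore, by (\ref{eq:good}),
\[
\sum_{k\in S}\alpha_k\big(\ip{x_k}\theta+\Delta_k\big)\ge\sum_{k\in S}\frac{\alpha_k|x_k|}{4\sqrt s}\ge\frac{\beta\tau\sqrt s}4\ge16\beta=2r .
\]

Let $\mathcal A$ be the event that all $\xi_k$, $k\in S$, equal the sign of $\ip a{T\theta}$, where the sign of $0$ is taken to be $1$. It has probability $2^{-s}$. Since $\pm a\in K$,
\[
\E[h_K(U_\xi\theta)\mid\mathcal A]\ge\big|\E[\ip a{U_\xi\theta}\mid\mathcal A]\big|\ge2r .
\]
Outside $\mathcal A$ we still have $h_K(U_\xi\theta)\ge r$, because $rB\subset K$ and the reflected points stay on the unit sphere. Now (\ref{eq:orbit}) gives (\ref{eq:excess}).
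\end{proof}

\begin{rem}
Allowing the target ball to have another center or radius does not help. The body $K'$ is symmetric, so its inradius is at most $w(K')=w(K)$ and its circumradius is $\rad(K')$. The proof shows that the ratio of these two radii exceeds $1+\varepsilon$.
\end{rem}

\section{Conclusions}

We have shown that Minkowski symmetrization has two thresholds in high dimension. A bounded distance from the ball takes $(1+o(1))n$ steps in the worst case, and an error tending to zero takes $(2+o(1))n$ steps. The upper bounds follow from one estimate for averages over reflected points. The lower bound follows from the orthogonality of a product of reflections.

Some finer questions remain. For fixed small $\varepsilon$ and large $n$, we have only placed $2-N(n,\varepsilon)/n$ between $c\varepsilon^2$ and $C/\log(1/\varepsilon)$. We do not know the smallest error attainable with $2n$ steps, or whether the term $2\lceil\sqrt n\rceil$ in Theorem \ref{thm:iso} can be removed.

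\begin{thebibliography}{99}

\bibitem{AAV} {\sc A.~R. Asadi, E.~Abbe, and S.~Verd\'u}, {\em Chaining mutual information and tightening generalization bounds}, Advances in Neural Information Processing Systems, 31 (2018).

\bibitem{Ball} {\sc K.~Ball}, {\em An elementary introduction to modern convex geometry}, in Flavors of Geometry, Cambridge University Press, 1997, pp.~1--58.

\bibitem{BLM} {\sc J.~Bourgain, J.~Lindenstrauss, and V.~D. Milman}, {\em Minkowski sums and symmetrizations}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1317, Springer, 1988, pp.~44--66.

\bibitem{BW} {\sc T.~Brady and C.~Watt}, {\em On products of Euclidean reflections}, Amer. Math. Monthly, 113 (2006), pp.~826--829.

\bibitem{Cimmino} {\sc G.~Cimmino}, {\em Calcolo approssimato per le soluzioni dei sistemi di equazioni lineari}, La Ricerca Scientifica, II (1938), pp.~326--333.

\bibitem{CD} {\sc D.~Coupier and Yu.~Davydov}, {\em Random symmetrizations of convex bodies}, Adv. in Appl. Probab., 46 (2014), pp.~603--621.

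\bibitem{K00} {\sc B.~Klartag}, {\em Remarks on Minkowski symmetrizations}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1745, Springer, 2000.

\bibitem{K02} {\sc B.~Klartag}, {\em $5n$ Minkowski symmetrizations suffice to arrive at an approximate Euclidean ball}, Ann. of Math., 156 (2002), pp.~947--960.

\bibitem{K04} {\sc B.~Klartag}, {\em Rate of convergence of geometric symmetrizations}, Geom. Funct. Anal., 14 (2004), pp.~1322--1338.

\bibitem{KM} {\sc B.~Klartag and V.~D. Milman}, {\em Isomorphic Steiner symmetrization}, Invent. Math., 153 (2003), pp.~463--485.

\bibitem{Marton} {\sc K.~Marton}, {\em A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory, 32 (1986), pp.~445--446.

\bibitem{Meckes} {\sc E.~S. Meckes}, {\em The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press, 2019.

\bibitem{OV} {\sc F.~Otto and C.~Villani}, {\em Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal., 173 (2000), pp.~361--400.

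\bibitem{RZ} {\sc D.~Russo and J.~Zou}, {\em Controlling bias in adaptive data analysis using information theory}, in Proceedings of AISTATS, 2016.

\bibitem{Shao} {\sc C.~Shao}, {\em A deterministic Kaczmarz algorithm for solving linear systems}, arXiv:2105.07736, 2021.

\bibitem{Stein} {\sc S.~Steinerberger}, {\em Surrounding the solution of a linear system of equations from all sides}, Quart. Appl. Math., 79 (2021), pp.~419--429.

\bibitem{Talagrand} {\sc M.~Talagrand}, {\em Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal., 6 (1996), pp.~587--600.

\bibitem{Ulivelli} {\sc J.~Ulivelli}, {\em Iterated Steiner symmetrization of convex bodies always converges in shape}, arXiv:2611.21167, 2026.

\bibitem{Ver} {\sc R.~Vershynin}, {\em High-Dimensional Probability}, Cambridge University Press, 2018.

\bibitem{Villani} {\sc C.~Villani}, {\em Optimal Transport: Old and New}, Springer, 2009.

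\end{thebibliography}

\end{document}
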